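\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\hh}{\hat h}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\re}{Re}

\title[Optimal bounds for simultaneously preperiodic points]{A height inequality and optimal bounds for simultaneously preperiodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a,b\in\bC$ with $a^d\ne b^d$. We count the parameters $c$ for which both points are preperiodic under $z^d+c$. Apart from finitely many pairs $(a,b)$ in each degree, there are at most $5$ such parameters if $d=2$, at most $2$ if $d$ is odd, and at most $3$ if $d\ge4$ is even. Each bound is attained infinitely often. For $d=2$ we also show, by a discrete energy estimate, that every pair admits fewer than $400$ parameters.
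\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$, let $f_c(z)=z^d+c$, and for $a,b\in\bC$ put
\[
S_{a,b}=\{c\in\bC: a\text{ and }b\text{ are both preperiodic for }f_c\}.
\]
In answer to a question of Zannier, Baker and DeMarco \cite{BD} proved:

\begin{thm*}[Baker, DeMarco 2011]
The set $S_{a,b}$ is finite if and only if $a^d\neq b^d$.
\end{thm*}

The first effective result is due to Fili \cite{Fili}, who used his metric of mutual energy to show that for $d=2$ every $c\in S_{0,1}$ has degree at most $108$. Buff \cite{Buff} then proved that this set is $\{-2,-1,0\}$, and Huguin \cite{Huguin} determined $S_{a,b}$ for $d=2$ and all rational integers $a,b$. For arbitrary pairs, Fu \cite{Fu} combined Fili's metric with the method of DeMarco, Krieger and Ye \cite{DKY} to prove that $|S_{a,b}|\le C(d)$ whenever $a^d\ne b^d$, with an unspecified constant $C(d)$.

Our first aim is to find the optimal constant, once finitely many pairs are set aside. Put
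\[
N=N(d)=\begin{cases}4&\text{if }d=2,\\ 1&\text{if $d$ is odd},\\ 2&\text{if $d\ge4$ is even}.\end{cases}
\]

\begin{thm}\label{thm:main}
Let $d\ge2$. For all but finitely many $(a,b)\in\bC^2$ with $a^d\ne b^d$,
\[
|S_{a,b}|\le N+1 .
\]
Equality holds for infinitely many pairs.
\end{thm}

Outside a set of bounded height the count drops by one, and both statements extend to parameters of small height. We write $h$ for the Weil height and $\hh_c$ for the canonical height of $f_c$.

\begin{thm}\label{thm:height}
The pairs with $a^d\ne b^d$ and $|S_{a,b}|>N$ are algebraic and have bounded height, whereas $|S_{a,b}|=N$ for uncountably many pairs. Moreover, there are $\ep,H>0$, depending only on $d$, such that for $a,b\in\Qbar$ with $a^d\ne b^d$ the set
\[
\{c\in\Qbar:\hh_c(a)+\hh_c(b)\le\ep\,(1+h(a)+h(b))\}
\]
has at most $N$ elements if $h(a)+h(b)>H$, and at most $N+1$ elements for all but finitely many pairs.
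\end{thm}

Since $S_{a,b}$ is stable under conjugation over $\bQ(a,b)$, a bound for its size also bounds the degrees of its elements over that field. In the quadratic family, then, Fili's $108$ can be replaced by $5$ for all but finitely many complex pairs, and by $4$ for all but finitely many pairs of any given degree over $\bQ$.

Our second aim is an explicit bound that allows no exceptions.

\begin{thm}\label{thm:explicit}
Let $d=2$. Then $|S_{a,b}|<400$ for all $a,b\in\bC$ with $a^2\ne b^2$. On the other hand, $|S_{1/4,\,3/4}|\ge9$.
\end{thm}

\begin{rmk}
The last assertion shows that exceptions do occur in Theorem~\ref{thm:main}. Our proof does not list them, so it does not replace the results of Buff and Huguin for particular pairs. Nor have we determined the maximum of $|S_{a,b}|$ over all pairs. For $d=2$ we know only that it lies between $9$ and $399$.
\end{rmk}

The main new ingredient is a height inequality for $N+1$ distinct parameters (Propositions \ref{prop:ff} and \ref{prop:nf}). It holds at every point of the space of tuples $(a,b,c_1,\dots,c_{N+1})$, and it is what determines $N$. Its proof starts from the tree structure of bounded orbits at a pole, which is also used in \cite{DKY,Fu}, and carries the expansions to second order. We then cut a variety with dense small points down to a curve and apply the rigidity theorems of Favre and Gauthier \cite{FG}.

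The idea of cutting along a preperiodicity condition appears in \cite{GHT,GNY,JX}. Indeed, Ji and Xie \cite{JX} have recently proved the relative dynamical Manin--Mumford and Bogomolov conjectures for non-exceptional split maps, which is far more general than our reduction. Their theorem does not say how many parameters can persist in a family of pairs, and it excludes $z^d$ and $z^2-2$, which we must count. We give a short direct reduction that includes these maps.

For Theorem \ref{thm:explicit} we regularize discrete measures as in \cite{FRL,Fili}, but use Harnack's inequality in place of the triangle inequality for the energy. This gives a saving that is linear in $|a^2-b^2|$.

\section{Background and Notation}

\subsection{Heights and marked pairs}
Varieties are defined over $\Qbar\subset\bC$, and curves are irreducible. On the function field of a curve we use the absolute values $|x|_v=e^{-\operatorname{ord}_v x}$, so that $h(x)=\deg x$ and
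\[
\hh_c(z)=\sum_vG_{c,v}(z),\qquad G_{c,v}(z)=\lim_{k\to\infty}d^{-k}\log^+|f_c^k(z)|_v .
\]
Here $G_{c,v}(z)=\log|z|_v$ if $|z|_v>\max(1,|c|_v^{1/d})$. The letter $C$ denotes a positive constant that may change from line to line. Over $\Qbar$ we have \cite{CS}
\begin{equation}\label{eq:cs}
|\hh_c(z)-h(z)|\le C(h(c)+1),
\end{equation}
and over function fields the same holds without the term $+1$.

Let $X_n\subset\mathbb A^{n+2}$ be the open set of points $y=(a,b,c_1,\dots,c_n)$ where
\[
\delta=a^d-b^d\quad\text{and}\quad V=\prod_{i<i'}(c_i-c_{i'})
\]
are nonzero. The \emph{marked pairs} are the $2n$ pairs $(c_i,a)$ and $(c_i,b)$. For a pair $(c,z)$ we write $z_k=f_c^k(z)$. Over $\Qbar$ or over a function field, set
\[
h_0(y)=h(a)+h(b)+\sum_ih(c_i),\qquad \hh(y)=\sum_i\bigl(\hh_{c_i}(a)+\hh_{c_i}(b)\bigr).
\]
A point of $X_n(\Qbar)$ has $\hh=0$ exactly when all $c_i$ lie in $S_{a,b}$.

\subsection{Heights of subvarieties}
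For an irreducible $Z\subset\bP^r$, let $h(Z)\ge0$ be its height for the canonical metric on $\mathcal O(1)$, the metric that defines the Weil height. We extend $h$ linearly to cycles. Let $\ess(Z)$ be the infimum of the $t$ for which the points of height at most $t$ are Zariski dense in $Z$. Zhang's inequalities \cite[Thm.~1.10]{Zhang} give
\begin{equation}\label{eq:zhang}
\ess(Z)\le \frac{h(Z)}{\deg Z}\le(\dim Z+1)\ess(Z).
\end{equation}
If $Q$ is a linear form with integer coefficients that does not vanish on $Z$, and $\|Q\|_1$ is the sum of the absolute values of its coefficients, the arithmetic B\'ezout inequality (see \cite{CLT} or \cite[\S2]{DKS}) gives
\begin{equation}\label{eq:bezout}
h(Z\cdot\operatorname{div}Q)\le h(Z)+\deg Z\cdot\log\|Q\|_1 .
\end{equation}

\subsection{Pairs on a curve}
A pair $(c,z)$ of regular functions on a curve $Y$ is \emph{active} if $\hh_c(z)>0$ over $\Qbar(Y)$. There are then a place $v$ and an index $k_0\ge1$ with
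\begin{equation}\label{eq:escape}
|z_{k+1}|_v=|z_k|_v^d>1\quad\text{for }k\ge k_0 .
\end{equation}
Let $\Sigma(c,z)$ be the set of points of $Y$ at which $z$ is preperiodic for $f_c$. The following fact is well known.

\begin{lemma}\label{lem:infinite}
If $(c,z)$ is active, then $\Sigma(c,z)$ is infinite.
\end{lemma}
\begin{proof}
By \eqref{eq:escape}, the degree of $(z_{k+2}-z_{k+1})/(z_{k+1}-z_k)$ tends to infinity. By Riemann--Hurwitz, so does the number of points of $Y$ where this function is $0$, $-1$ or $\infty$. These points lie in $\Sigma(c,z)$.
\end{proof}

Suppose that $Y$ is smooth and affine, and let $g=\lim d^{-k}\log^+|z_k|$ on $Y(\bC)$. The \emph{bifurcation locus} of an active pair is the boundary of $\{g=0\}$. It is nonempty, has no isolated points, and lies in the closure of $\Sigma(c,z)$. The pair is \emph{integrable} if $f_c$ is everywhere conjugate to a monomial or to plus or minus a Chebyshev polynomial, that is, if $c\equiv0$, or if $d=2$ and $c\equiv-2$. We need the following cases of \cite[Thms.~A and B]{FG}.

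\begin{thm*}[Favre, Gauthier]
Let $(c,z)$ and $(c',z')$ be active pairs on $Y$.
\begin{enumerate}
\item[(A)] If the bifurcation locus of $(c,z)$ meets some open disc in exactly a smooth arc, then $(c,z)$ is integrable.
\item[(B)] If neither pair is integrable and $\Sigma(c,z)\cap\Sigma(c',z')$ is infinite, then there are nonconstant polynomials $R,\tau,\pi$ over $\bC(Y)$ and integers $s,s'\ge1$, $k,k'\ge0$ with
\[
\tau\circ f_c^s=R\circ\tau,\qquad\pi\circ f_{c'}^{s'}=R\circ\pi,\qquad\tau(z_k)=\pi(z'_{k'}).
\]
\end{enumerate}
\end{thm*}

\section{The height inequality}

\begin{prop}\label{prop:ff}
Let $n\ge N+1$. There is $C=C(d,n)$ such that $h_0(y)\le C\,\hh(y)$ for every function field $K$ of a curve and every $y\in X_n(K)$.
\end{prop}

It suffices to treat $n=N+1$. Put $M_v=\max_i(1,|a|_v,|b|_v,|c_i|_v^{1/d})$. Call $v$ \emph{tame} if $M_v>1$ and $|z_k|_v\le M_v$ for all marked pairs and all $k\le5$.

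\begin{lemma}\label{lem:U}
There is a polynomial $U$ in $a,b,c_1,\dots,c_n$, with integer coefficients and of degree bounded in terms of $d$, such that $U(y)\ne0$ and $|U(y)|_v\le M_v^{-1}$ at every tame place.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:ff}]
If $v$ is not tame, some marked pair has $G_{c,v}(z)\ge d^{-5}\log M_v$. Also $|U(y)|_v\le M_v^C$ at every place. The product formula now gives
\[
\sum_{v\text{ tame}}\log M_v\le C\sum_{v\text{ not tame}}\log M_v\le Cd^5\,\hh(y).
\]
As $h_0(y)\le C\sum_v\log M_v$, the proposition follows.
\end{proof}

\subsection{Expansions at a tame place}\label{sec:exp}
Fix a tame place $v$. Since $|a^d+c_i|_v$ and $|b^d+c_i|_v$ are at most $M_v$, we have $|a|_v=|b|_v=M_v$. Put
\[
\wt(u)=\frac{\log|u|_v}{\log M_v},\qquad q=\frac1{da^{d-1}},\qquad\text{so that }\wt(q)=1-d .
\]
Error terms $O(\cdot)$ refer to $|\cdot|_v$, while ``modulus'' means the complex absolute value of a constant.

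Let $c$ be one of the $c_i$, and write $x_k=f_c^k(a)$, $y_k=f_c^k(b)$. Then $x_k^d=a^d+x_{k+1}-x_1$ and $y_k^d=a^d+y_{k+1}-x_1$. So for $1\le k\le4$ there are $d$th roots of unity $\alpha_k,\beta_k$ with $x_k/a=\alpha_k+O(q)$ and $y_k/a=\beta_k+O(q)$. For $k\le3$ we get, more precisely,
\begin{equation}\label{eq:digits}
\begin{aligned}
x_k&=a\alpha_k\bigl(1+q(\alpha_{k+1}-\alpha_1)+O(q^2)\bigr),\\
y_k&=a\beta_k\bigl(1+q(\beta_{k+1}-\alpha_1)+O(q^2)\bigr).
\end{aligned}
\end{equation}
Put $A_k=\alpha_1\cdots\alpha_k$ and $B_k=\beta_1\cdots\beta_k$. Let $\sigma(u,u')$ be the polynomial $(u^d-u'^d)/(u-u')$. If $\alpha^d=1$ and $\lambda,\lambda'=O(1)$, then
\begin{equation}\label{eq:sigma}
\sigma\bigl(a\alpha(1+q\lambda),\,a\alpha(1+q\lambda')\bigr)=\frac1{q\alpha}\Bigl(1+\frac{d-1}2\,q(\lambda+\lambda')+O(q^2)\Bigr).
\end{equation}

Let $j$ be the least $k\le4$ with $\alpha_k\ne\beta_k$, and let $j=5$ if there is none. From $x_j-y_j=\delta\prod_{k<j}\sigma(x_k,y_k)$ we obtain
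\[
\wt(\delta)\le1-(j-1)(d-1),\quad\text{with equality if }j\le4 .
\]
For $j\le3$, formulas \eqref{eq:digits} and \eqref{eq:sigma} give
\begin{gather}
\delta=aq^{j-1}D\bigl(1+q\Theta+O(q^2)\bigr),\qquad D=A_j-B_j\neq0,\label{eq:delta}\\
\Theta=\frac{A_{j+1}-B_{j+1}}D+\bigl((j-1)(d-1)-1\bigr)\alpha_1-\frac{d-1}2\sum_{k=2}^j(\alpha_k+\beta_k).\notag
\end{gather}
Since $\delta$ does not involve $c$, \emph{the numbers $j$, $D$ and $\Theta$ are the same for all the parameters.}

Let $c'$ be a second parameter, whose data we mark with primes, and let $\gamma=c-c'=x_1-x_1'=y_1-y_1'$. We say that $c$ and $c'$ \emph{split at level $l$}, where $l$ is the least $k\le4$ with $\alpha_k\ne\alpha_k'$, or $l=5$ if there is none. From $x_{k+1}-x'_{k+1}=(x_k-x_k')\sigma(x_k,x_k')+\gamma$ we obtain
\[
\wt(\gamma)\le1-(l-1)(d-1),\quad\text{with equality if }l\le4 .
\]
The $\beta_k$ therefore define the same level, and for $l\le4$,
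\begin{equation}\label{eq:gamma}
\gamma=aq^{l-1}\bigl(A_l-A_l'+O(q)\bigr)=aq^{l-1}\bigl(B_l-B_l'+O(q)\bigr).
\end{equation}
Hence $A_l-B_l=A'_l-B'_l$. If $A\ne B$ have modulus one, the only other way to write $A-B$ as a difference of numbers of modulus one is $(-B)-(-A)$. A splitting at level $l\le4$ thus requires
\begin{equation}\label{eq:rule}
A_l=B_l\qquad\text{or}\qquad(A_l',B_l')=(-B_l,-A_l)\ \text{ with }\ B_l\ne\pm A_l .
\end{equation}
The second alternative occurs only for even $d\ge4$.

\subsection{Proof of Lemma \ref{lem:U}}
We need $U(y)\ne0$ and $\wt(U)\le-1$ at every tame place.

\subsubsection*{Odd $d\ge5$} Here $n=2$, and \eqref{eq:rule} excludes $l=j=1$. So $\wt(\gamma\delta)\le3-d$, and we take $U=\gamma\delta$.

\subsubsection*{Even $d\ge6$} Here $n=3$, and we take $U=V\delta$. If $j=1$, then $\alpha_1$ takes at most two values by \eqref{eq:rule}. So $\wt(V)\le4-d$ and $\wt(U)\le5-d$. If $j\ge2$, then again $\wt(U)\le3+(2-d)=5-d$.

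\subsubsection*{The case $d=2$} Here $n=5$. Let $l_1<l_2<l_3$ be the first three levels at which splitting has not been ruled out. Each of $l_1,l_2$ divides a class of parameters into at most two. So at most six of the ten pairs split at $l_1$, and at most nine split at $l_1$ or $l_2$. Hence
\[
\wt(V)\le20-6l_1-3l_2-l_3 .
\]
By \eqref{eq:rule}, level $j$ is ruled out when $j\le4$.

If $j=2$, then $\Theta=(A_3-B_3)/D$ and $\delta=\pm(1+q\Theta+O(q^2))$. Level $3$ is ruled out unless $\Theta=0$.

If $j=3$, then $\Theta=(A_4-B_4)/D+\alpha_1-\alpha_2$, and the first term is $0$ or $\pm1$. If $\Theta$ is odd, then $A_4\ne B_4$ for all parameters, which rules out level $4$. If $\Theta$ is even, then $\alpha_2=\alpha_1-\Theta$, which rules out level $2$.

For $U=V^3\delta^{10}(\delta^2-1)^2$ we obtain these upper bounds:
\[
\begin{array}{l|c|r|r|r|r}
&l_1,l_2,l_3&\wt(V)&\wt(\delta)&\wt(\delta^2-1)&\wt(U)\\\hline
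j=1&2,3,4&-5&1&2&-1\\
j=2,\ \Theta=0&1,3,4&1&0&-2&-1\\
j=2,\ \Theta\ne0&1,4,5&-3&0&0&-9\\
j=3,\ \Theta\text{ odd}&1,2,5&3&-1&0&-1\\
j=3,\ \Theta\text{ even}&1,4,5&-3&-1&0&-19\\
j\ge4&1,2,3&5&-2&0&-5
\end{array}
\]
This suffices unless $\delta^2=1$ in $K$. In that case $j=2$ and $\Theta=0$ at every tame place, so $\beta_2=-\alpha_2$ and $\beta_3=-\alpha_3$. Thus
\[
x_2+y_2=\frac{x_3-y_3}{x_2-y_2}=\pm1+O(q).
\]
Now $(x_2+y_2)^2-1$ is a quartic polynomial in $c$, so it is nonzero at one of the five parameters. We take that value as $U$.

\subsubsection*{The case $d=3$} Here $n=2$, and $\wt(\gamma\delta)\le-2$ unless $\{l,j\}=\{1,2\}$. In the latter case
\[
\gamma\delta=\tfrac13(A_l-A_l')(A_j-B_j)+O(q),
\]
and the main term is a sixth root of unity. So $U=\gamma\delta((\gamma\delta)^6-1)$ works if it is nonzero.

Otherwise $\gamma\delta$ is constant, and $\{l,j\}=\{1,2\}$ at every tame place. We show that $j=2$ at all of them, so that $U=\delta$ works. Suppose that $j=1$ and $l=2$. Then $A_2=B_2$ and $A_2'=B_2'$, so $\Theta=-\alpha_1$. Expanding $\gamma=(x_2-x_2')/(1+\sigma(x_1,x_1'))$ by \eqref{eq:digits} and \eqref{eq:sigma}, we find
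\[
\frac{3\gamma\delta}{D(A_2-A_2')}=1+q\Bigl(\frac{A_3-A_3'}{A_2-A_2'}-(\alpha_1+\alpha_2+\alpha_2')\Bigr)+O(q^2).
\]
The coefficient of $q$ must vanish. Its first term has modulus $0$ or $1$, and its second has modulus $0$ or $\sqrt3$. So both are zero, and $A_2+A_2'=-\alpha_1^2$. Expanding $\gamma=(y_2-y_2')/(1+\sigma(y_1,y_1'))$ gives the same formula with $B,\beta$ in place of $A,\alpha$, so $B_2+B_2'=-\beta_1^2$. Hence $\alpha_1=\beta_1$, contrary to $j=1$.

\subsubsection*{The case $d=4$} Here $n=3$. Put $\Omega=2\delta^2+\sum_{i<i'}(c_i-c_{i'})^2$.

If $j=1$ and $\alpha_1$ is not the same for all parameters, then by \eqref{eq:rule} the pair $(\alpha_1,\beta_1)$ equals $(\alpha,\beta)$ for one parameter $c$ and $(-\beta,-\alpha)$ for the other two, $c'$ and $c''$, where $\beta^2=-\alpha^2$. As $(\alpha-\beta)^2+(\alpha+\beta)^2=0$, we get $\Omega=O(a^2q)$.

If $j=2$, put $s=\alpha_2+\beta_2\in\{0,\pm1\pm\ii\}$, so that $\Theta=(A_3-B_3)/D+2\alpha_1-\frac32s$. In the maximum norm on $\bC=\mathbb R^2$ the first term has norm at most $1$. Hence any two parameters satisfy
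\[
\bigl\|2(\alpha_1-\alpha_1')-\tfrac32(s-s')\bigr\|\le2 .
\]
Choose two with $\alpha_1'=\pm\alpha_1$. Since $D$ determines $\alpha_1s=A_2+B_2$ up to sign, we have $s'=\pm s$. If $s'\ne s$, both coordinates of $\frac32(s-s')$ are $\pm3$, while one coordinate of $\alpha_1-\alpha_1'$ is zero, which is impossible. So $s'=s$, whence $\alpha_1'=\alpha_1$, and then $\alpha_2'=\alpha_2$ because $D$ is common to both. These two parameters split at a level $l\ge3$.

For $U=V^3\delta^4\Omega^5$ we obtain these upper bounds:
\[
\begin{array}{l|r|r|r|r}
&\wt(V)&\wt(\delta)&\wt(\Omega)&\wt(U)\\\hline
j=1,\text{ two values of }\alpha_1&0&1&-1&-1\\
j=1,\text{ one value of }\alpha_1&-6&1&2&-4\\
j=2&-3&-2&2&-7\\
j\ge3&3&-5&2&-1
\end{array}
\]
If $\Omega=0$ in $K$, we take $U=V$ instead. When $\alpha_1$ takes one value, $\wt(V)\le-6$. Otherwise $\sum(c_i-c_{i'})^2$ has weight $2$, because no three fourth roots of unity form an equilateral triangle. So $j=1$, and we are in the first row. It is enough to show that $A_2'=A_2''$, for then $\wt(V)\le-3$. By \eqref{eq:digits},
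\begin{align*}
c-c'&=a(\alpha+\beta)+aq(A_2-A_2'-2\alpha^2)+O(aq^2),\\
\delta&=aD+aq(A_2-B_2-\alpha D)+O(aq^2),
\end{align*}
where $D=\alpha-\beta$ and $\alpha+\beta=D\beta/\alpha$. The coefficient of $a^2q$ in $\Omega$ vanishes, so
\begin{equation}\label{eq:four}
(\beta/\alpha)(2A_2-A_2'-A_2''-4\alpha^2)+2(A_2-B_2-\alpha D)=0 .
\end{equation}
Thus $A_2'+A_2''\in2\bZ[\ii]$. If $A_2'\ne A_2''$, this forces $A_2''=-A_2'$, and then $A_2'=B_2'$ by \eqref{eq:rule}. Comparing $\Theta$ for $c$ and $c'$ gives $A_2-B_2=D(\alpha+\beta)=2\alpha^2$, so $A_2=\alpha^2$. The left side of \eqref{eq:four} is then $-2\beta^2\ne0$, a contradiction. \qed

\subsection{From function fields to number fields}
Let $n\ge N+1$. Embed $X_n$ in a product of projective lines by its coordinates together with the iterates $z_1,\dots,z_m$ of all marked pairs, and then in a projective space by the Segre map. Let $h_m$ be the resulting Weil height, which is the sum of the heights of these functions. For $Y\subset X_n$, let $Y_m$ be the closure of the image of $Y$. By \eqref{eq:cs}, for $m\geq1$,
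\begin{equation}\label{eq:hm}
d^m\hh-C(h_0+1)\le h_m\le2d^m\hh+Cm(h_0+1),
\end{equation}
again without the terms $+1$ over function fields. From now on constants may depend on $Y$, but not on $m$. The use of Siu's criterion below follows Dimitrov, Gao and Habegger \cite{DGH}.

\begin{prop}\label{prop:nf}
Let $n\ge N+1$.
\begin{enumerate}
\item If $Y\subset X_n$ is irreducible of dimension $e$, then $C^{-1}d^{me}\le\deg Y_m\le Cd^{me}$.
\item We have $h_0\le C(\hh+1)$ on all of $X_n(\Qbar)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $e\ge1$. The embedding is given by polynomials of degree at most $Cd^m$, which gives the upper bound in (1).

Let $L_m$ be the hyperplane class on $Y_m$, and let $L_0$ be the pullback of the hyperplane class under the projection $Y_m\to Y_0$. By Proposition \ref{prop:ff} and \eqref{eq:hm}, there is $\kappa>0$ such that, for large $m$, every curve $\Gamma\subset Y_m$ meeting $Y$ satisfies $L_m\cdot\Gamma\ge\kappa d^mL_0\cdot\Gamma$. Both classes are base point free, so each product $L_m^rL_0^{e-1-r}$ is represented by a sum of such curves. Therefore
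\[
L_m^e\ge\kappa d^mL_m^{e-1}L_0\ge\dots\ge(\kappa d^m)^eL_0^e ,
\]
which proves (1).

By the first of these inequalities and Siu's criterion \cite[Thm.~2.2.15]{Laz}, the class $L_m-\lambda L_0$ is big for $\lambda=\lfloor\kappa d^m/(2e)\rfloor$. So $h_m-\lambda h_0$ is bounded below on a dense open subset of $Y$. Fix $m$ so large that $\lambda$ exceeds the coefficient $Cm$ in \eqref{eq:hm}. Then (2) holds on that open subset, and Noetherian induction gives it on $X_n$.
\end{proof}

\section{Application to the unlikely intersection problem}

Call an irreducible closed subvariety $Y\subset X_n$ \emph{small} if $\{\hh<\ep\}$ is Zariski dense in $Y$ for every $\ep>0$. We will show that the small subvarieties of $X_{N+2}$ are points.

\subsection{Reduction to curves}

\begin{lemma}\label{lem:aux}
Fix $k\ge0$ and $p,k_0\ge1$, and let $P=z_{k+p}-z_k\in\bZ[c,z]$. For large $m$ there are $e_I\in\{0,\pm1\}$, not all zero, such that
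\[
Q=\sum_{I\subset\{k_0,\dots,m\}}e_I\prod_{l\in I}z_l
\]
is divisible by $P^{m^2}$.
\end{lemma}
\begin{proof}
Define $Z_l\in\bZ[c,z,T]$ by $Z_0=z$ and $Z_l=Z_{l-1}^d+c+\chi_l(T-P)$, where $\chi_l=1$ for $l=k+p,k+2p,\dots$ and $\chi_l=0$ otherwise. At $T=P$ we recover $z_l$. At $T=0$ we get a polynomial $r_l$ from the finite set $\{z_0,\dots,z_{k+p-1}\}$.

Let $\rho\ge2$, and let $c,z$ be complex numbers with $|c|,|z|\le\rho$. As long as $|Z_{l-1}-r_{l-1}|\le1$, we have $|Z_l-r_l|\le\rho^C|Z_{l-1}-r_{l-1}|+|T|$. So $|Z_l|\le\rho^C$ for all $l\le m$ when $|T|\le\rho^{-Cm}$. By Cauchy's estimate, for $s<m^2$ the coefficient of $T^s$ in $\prod_{l\in I}Z_l$ has absolute value at most $\rho^{Cm^3}$. This holds for every $\rho\ge2$, so that coefficient is a polynomial in $c,z$ of degree at most $Cm^3$, with integer coefficients bounded by $2^{Cm^3}$.

The $2^{2^{m-k_0+1}}$ subset sums of these products therefore take at most $2^{Cm^{11}}$ values modulo $T^{m^2}$. For large $m$ two of them agree. Subtract them and put $T=P$.
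\end{proof}

\begin{prop}\label{prop:cut}
Let $n\ge N+1$, let $Y\subset X_n$ be small, and let $(c,z)$ be a marked pair that is active on some curve in $Y$. Then every irreducible component $Y'$ of $Y\cap\{z_{k+p}=z_k\}$ is small and has codimension one in $Y$.
\end{prop}
\begin{proof}
By \eqref{eq:escape}, $z_{k+p}-z_k$ does not vanish identically on $Y$, so $Y'$ has codimension one. Take $k_0$ from \eqref{eq:escape} and $Q$ from Lemma \ref{lem:aux}. The products occurring in $Q$ have distinct absolute values at $v$, so $Q$ does not vanish identically on $Y$. It is a linear form in the Segre coordinates with $\|Q\|_1\le2^m$, and $Y'_m$ has multiplicity at least $m^2$ in $Y_m\cdot\operatorname{div}Q$.

Since $Y$ is small, Proposition \ref{prop:nf}(2) and \eqref{eq:hm} give $\ess(Y_m)\le Cm$. By \eqref{eq:zhang} and \eqref{eq:bezout},
\[
m^2\deg Y'_m\cdot\ess(Y'_m)\le m^2h(Y'_m)\le Cm\deg Y_m .
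\]
Proposition \ref{prop:nf}(1) now yields $\ess(Y'_m)\le Cd^m/m$. But $h_m\ge(d^m-C)\hh-C$, by \eqref{eq:hm} and Proposition \ref{prop:nf}(2). Hence $\hh\le C/m$ on a Zariski dense subset of $Y'$, for every large $m$.
\end{proof}

\subsection{Excluding small curves}
We first make the conclusion of (B) explicit for our family.

\begin{lemma}\label{lem:relation}
Let $(c,z)$ and $(c',z')$ be active pairs on a curve $Y$, with $c$ nonconstant and $\Sigma(c,z)=\Sigma(c',z')$. Then $c'=\zeta c$ with $\zeta^{d-1}=1$, and $z'_{k'}=\zeta z_k$ for some $k,k'$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is smooth and affine. Suppose first that $(c',z')$ is integrable. The Julia set $J$ of $f_{c'}$ is a circle or a segment, and $\Gamma=z'^{-1}(J)$ is the set of accumulation points of $\Sigma(c,z)$. So the bifurcation locus of $(c,z)$ lies in $\Gamma$, and its function $g$ vanishes on $\Gamma$. Take a point of the bifurcation locus near which $\Gamma$ is a smooth arc cutting a small disc in two. On each half $g$ is either zero or everywhere positive, and it is positive on at least one. So the whole arc lies in the bifurcation locus. This contradicts (A).

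Thus (B) applies. Over an algebraic closure of $\bC(Y)$ we may take $R$ monic and centered. Let $\Phi_R(w)=w+O(1/w)$ and
\[
\Phi_c(w)=w\prod_{r\ge0}\Bigl(1+\frac c{f_c^r(w)^d}\Bigr)^{1/d^{r+1}}=w+\frac cd\,w^{1-d}+\cdots
\]
be the formal B\"ottcher coordinates. The series $\Phi_R\circ\tau\circ\Phi_c^{-1}$ commutes with $w\mapsto w^{\deg R}$, and likewise for $\pi$. Hence
\[
\Phi_R\circ\tau=\xi\,\Phi_c^{\,p},\qquad\Phi_R\circ\pi=\xi'\,\Phi_{c'}^{\,p'},
\]
where $\xi,\xi'$ are roots of unity and the exponents $p=\deg\tau$, $p'=\deg\pi$ denote ordinary powers. If $d\mid p$, then $\tau=\tau_1\circ f_c$ with $\tau_1=\Phi_R^{-1}(\xi\Phi_c^{\,p/d})$, which must be a polynomial. After increasing $k$ and $k'$ we may therefore assume that $d$ divides neither $p$ nor $p'$.

The coefficient of $w^{p-dr}$ in $\Phi_c^{\,p}$ is a polynomial in $c$ over $\bQ$ with leading term $\binom{p/d}{r}c^r$. It is nonzero because $c$ is nonconstant. But $\tau=\xi\Phi_c^{\,p}+O(w^{-p})$ is a polynomial, so no exponent $p-dr$ lies strictly between $-p$ and $0$. Hence $p<d$ and $\tau=\xi w^p$. The second term of $\Phi_R$ then has exponent $1-d/p$ and a nonconstant coefficient.

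If $c'$ were constant, then $\pi$, and hence $\Phi_R$, would have constant coefficients. So $c'$ is nonconstant, and the same argument gives $\pi=\xi'w^{p'}$ and $p'=p$. Now $\lambda=z'_{k'}/z_k$ satisfies $\lambda^p=\xi/\xi'$, and therefore $\Phi_{c'}(\lambda w)=\lambda\Phi_c(w)$. Comparing second terms gives $c'=\zeta c$ with $\zeta=\lambda^d$, so $z'_{k'+1}=\zeta z_{k+1}$. Taking $d$th powers gives $\Phi_{c'}(\zeta f_c(w))=\zeta\Phi_c(f_c(w))$. Hence also $c'=\zeta^dc$, and $\zeta^{d-1}=1$.
\end{proof}

\begin{prop}\label{prop:nocurve}
There is no small curve in $X_{N+2}$.
\end{prop}
\begin{proof}
Let $Y$ be one. By Proposition \ref{prop:ff} some marked pair is active. By Proposition \ref{prop:cut}, every active marked pair has $\Sigma(c,z)=Y\cap\{\hh=0\}$, and this set is infinite by Lemma \ref{lem:infinite}. By the theorem of Baker and DeMarco, $a$ and $b$ are not both constant. Say $a$ has a pole $v$.

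Let $I$ be the set of $i$ for which $(c_i,a)$ or $(c_i,b)$ is active. By Proposition \ref{prop:ff} at most $N$ indices lie outside $I$, so $|I|\ge2$. Suppose that all $c_i$ with $i\in I$ are constant. Then the pairs $(c_i,a)$ are active, so the maps $f_{c_i}$ have the same preperiodic points up to a finite set. They then have the same Julia set and the same B\"ottcher coordinate, which is impossible as the $c_i$ are distinct.

So one of these parameters, say $c$, is nonconstant. By Lemma \ref{lem:relation}, $c_i=c/\omega_i$ for $i\in I$, where the $\omega_i$ are distinct $(d-1)$st roots of unity. Multiplication by $\omega_i$ conjugates $f_{c_i}$ to $f_c$, and sends $f_{c_i}(a)$ and $f_{c_i}(b)$ to
\[
u_i=\omega_ia^d+c\quad\text{and}\quad \tilde u_i=\omega_ib^d+c .
\]
Put $M=\max(|a|_v^d,|c|_v)$. We claim:
\begin{itemize}
\item[$(*)$] If $u\ne u'$ are among these functions and $|u|_v=|u'|_v=M$, then the value of $u/u'$ at $v$ is a root of unity other than $1$ whose order divides a power of $d$.
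\end{itemize}
Indeed, $(c,u)$ and $(c,u')$ are active, so $f_c^k(u)=f_c^{k'}(u')$ by Lemma \ref{lem:relation}. Comparing leading terms at $v$ shows that $k=k'$ and that the value is a $d^k$th root of unity. If it were $1$, every factor in
$f_c^k(u)-f_c^k(u')=(u-u')\prod_{r<k}\sigma(f_c^r(u),f_c^r(u'))$
would be nonzero. This proves $(*)$.

At most one $u_i$ has $|u_i|_v<M$. Suppose that some index lies outside $I$. For that parameter the orbits of $a$ and $b$ are bounded at $v$, so they stay in the disc of radius $|a|_v$. Thus $|\delta|_v\le|a|_v<M$. For $i\in I$ with $|u_i|_v=M$, the ratio $u_i/\tilde u_i$ then has value $1$ at $v$, contrary to $(*)$.

Hence $|I|=N+2\ge3$. The coefficients of order $M$ of $u_1,u_2,u_3$ have the form $\omega_i\alpha+\beta$ with $(\alpha,\beta)\ne(0,0)$. By $(*)$, neither $\alpha$ nor $\beta$ is zero, and the nonzero coefficients have equal moduli. Three points of a circle not centered at $0$ cannot have equal moduli. So one coefficient vanishes, and the other two are $\beta(1-\omega)$ and $\beta(1-\bar\omega)$ for a nonreal $(d-1)$st root of unity $\omega$. Their ratio is $-\omega$. By $(*)$ the order of $\omega$ divides both $d-1$ and some $2d^k$, so $\omega=\pm1$, a contradiction.
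\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:height}}
Suppose that $a^d\ne b^d$ and that $c_1,\dots,c_{N+1}\in S_{a,b}$ are distinct. If $(a,b,c_1,\dots,c_{N+1})$ were not algebraic, its Zariski closure over $\Qbar$ would contain a curve in $X_{N+1}$ on which all marked pairs are identically preperiodic. This contradicts Proposition \ref{prop:ff}. So the point is algebraic, and its height is bounded by Proposition \ref{prop:nf}(2). For small $\ep$ the same proposition bounds $h_0$ whenever $n\in\{N+1,N+2\}$ and $\hh\le n\ep(1+h_0)$. This gives the constant $H$, and shows that $\hh\le C\ep$ at such points.

Let $Y\subset X_{N+2}$ be small of dimension at least $2$. By Proposition \ref{prop:ff}, on any curve in $Y$ some marked pair is active. By Lemma \ref{lem:infinite} that pair is preperiodic at some point of $Y$. So Proposition \ref{prop:cut} provides a small subvariety of codimension one. Repeating this we reach a small curve, contrary to Proposition \ref{prop:nocurve}. Thus no subvariety of positive dimension is small. By Noetherian induction, $\{\hh<\ep'\}\subset X_{N+2}(\Qbar)$ is finite for some $\ep'>0$. This proves all the upper bounds.

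For sharpness we exhibit a curve of pairs with $N$ parameters. If $d=2$, take $a^2-b^2=1$. Then
\begin{align*}
c=-a^2+a&:\quad a\mapsto a,\qquad b\mapsto a-1\mapsto1-a\mapsto1-a,\\
c=-a^2+b&:\quad a\mapsto b\mapsto b-1\mapsto-b\mapsto b-1,
\end{align*}
and changing the sign of $a$ or $b$ gives two more parameters. If $d\ge3$, take a component of $\sigma(a,b)=1$, so that $a^d-b^d=a-b$. Then $c=a-a^d$ fixes both points. For even $d$, the parameter $c=-b-a^d$ sends $\pm a$ to $-b$ and $\pm b$ to $-a$. In each case these $N$ parameters are distinct functions on the curve, so $|S_{a,b}|=N$ at its transcendental points.

Finally, put $c_{N+1}=-a^2-a-1$ if $d=2$, and $c_{N+1}=e^{2\pi\ii/d}a-a^d$ if $d\ge3$. This function differs from the previous ones and makes $a$ identically preperiodic. We obtain a curve in $X_{N+1}$ on which $(c_{N+1},b)$ must be active, by Proposition \ref{prop:ff}. Lemma \ref{lem:infinite} gives infinitely many pairs with $|S_{a,b}|\ge N+1$. \qed

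\section{An effective bound for the quadratic family}

Let $d=2$, and suppose that $a^2\ne b^2$ and that $S_{a,b}$ contains $400$ distinct parameters $c_i$. By Theorem \ref{thm:height} all these numbers lie in a number field. We will contradict the product formula for
\[
W=2^{1664}\,V\,(2\delta)^{5516}.
\]
We keep the notation $x_k,y_k$. Both are monic of degree $2^{k-1}$ in $c$. For $0\le\nu<400$ let $s(\nu)$ be the binary digit sum of $\nu$, and let $P_\nu$ be the product of $s(\nu)$ distinct $x_k$ that has degree $\nu$. Then $V=\pm\det(P_\nu(c_i))$. The exponents in $W$ are $\sum s(\nu)=1664$ and $\sum\lfloor\nu/14\rfloor=5516$.

\subsection{The finite places}

\begin{lemma}\label{lem:finite}
At every finite place, $|W|\le1$.
\end{lemma}
\begin{proof}
Put $r=\max(1,|2a|)$. In the coordinate $w=z-a$ the map $f_c$ is $w^2+2aw+(x_1-a)$. Since $w=0$ does not escape, $|x_1-a|\le r$, and then every preperiodic point has $|w|\le r$. So $|\delta|\le r$. Using $x_k-a$ in place of $x_k$ in $P_\nu$ gives $|V|\le r^{1664}$. This settles the case $|2|r\le1$.

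Suppose that $|2|r>1$. Every preperiodic point then lies within distance $1$ of exactly one of $\pm a$. Two points $z,z'$ in the same disc have $|z+z'|=r$. In different discs they have $|z-z'|=r$ and $|z+z'|\le1$. As in Section \ref{sec:exp}, it follows that $|\delta|=r^{2-j}$ and $|c-c'|=r^{2-l}$. Here $j$ is the first time at which $x_k,y_k$ lie in different discs, and $l$ is the first such time for $x_k,x'_k$.

If $j\ge3$, then $|W|\le r^{1664-5516}$. Let $j\le2$. Then $|x_j+y_j|\le1$ for every parameter. The values of $x_j+y_j$ at $c$ and $c'$ differ by $2\gamma$ if $j=1$, and by $2\gamma(1+x_1+y_1-\gamma)$ if $j=2$. If $l=j$ this difference has absolute value $|2|r>1$. So none of the $79800$ pairs splits at level $j$. Of the remaining levels, the first splits at most $40000$ pairs, and the first two split at most $60000$. Hence $|V|\le r^{-39800}$ if $j=1$, and $|V|\le r^{-19600}$ if $j=2$. In both cases $|W|\le1$.
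\end{proof}

\subsection{The archimedean places}
Fix a complex embedding. Define $R_c\ge1$ by $R_c^2-R_c=|c|$, so that bounded orbits of $f_c$ stay in $|z|\le R_c$. If the orbit of $a$ is bounded, then $|c|\le R_c+|a|^2$, and therefore
\begin{equation}\label{eq:R}
|a|\le R_c\le1+\sqrt{1+|a|^2}.
\end{equation}
Put $t=\min_iR_{c_i}$. Then $|a|,|b|\le t$ and $|\delta|\le2t$.

\begin{lemma}\label{lem:smallt}
If $t\le2.6$, then $|W|<1$.
\end{lemma}
\begin{proof}
Let $M_a$ be the set of $c$ for which $a$ has bounded orbit. Its Green's function $g_a=\lim2^{1-k}\log^+|x_k|$ is subharmonic on $\bC$ and harmonic off $M_a$ \cite[\S3]{BD}. Near infinity,
\[
g_a(c)=\log|x_1|+\sum_{k\ge1}2^{-k}\log\Bigl|1+\frac c{x_k^2}\Bigr|=\log|c|+\re\frac{a^2+1/2}c+O(|c|^{-2}).
\]
By \eqref{eq:R}, all $|x_k|$ are less than $3.786$ on $M_a$.

Let $E$ be the union of the closed discs of radius $10^{-7}$ about the $c_i$. On such a disc $x_k$ differs from its central value by at most $e_k$, where $e_1=10^{-7}$ and $e_{k+1}=e_k(7.58+e_k)+10^{-7}$. One finds $e_5<3.81\cdot10^{-4}$, $e_8<0.167$ and $e_{10}<11.5$. So $|x_{10}|<15.3$ and $|c|<11$ on $E$. By induction $|x_{10+k}|+1\le16.3^{2^k}$, and hence
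\[
g_a\le2^{-9}\log16.3<\eta:=0.0055\quad\text{on }E .
\]

Since $x_2=(c+a^2+\frac12)^2-(a^2+\frac14)$, the set $M_a\cup E$ lies in
\[
K_a=x_2^{-1}\bigl(\{|w|\le3.79\}\cup[0,-a^2-\tfrac14]\bigr),
\]
which is a continuum with connected complement. A disc of radius $R$ with a radial segment reaching distance $L\ge R$ from its center has capacity $(L+R)^2/(4L)$. As $|a^2+\frac14|\le7.01$, the capacity of $K_a$ is at most $10.8/(2\sqrt{7.01})<2.04$.

Let $g_E$ be the Green's function of $E$, and let $\rho=-\log\operatorname{cap}E$. By the maximum principle $g_E-g_a+\eta\ge0$. This function is harmonic off $K_a$, and near infinity it equals
\[
\rho+\eta+\re\frac{\lambda-a^2}c+O(|c|^{-2}),
\]
where $\lambda$ depends only on $E$. Harnack's inequality, transported by the Riemann map of the complement of $K_a$, gives $|\lambda-a^2|\le2\cdot2.04\,(\rho+\eta)$. The same holds for $b$. Adding, we get
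\[
|\delta|\le8.16\,(\rho+\eta).
\]

Now spread mass $1/400$ uniformly on the boundary circle of each disc. The energy of this measure is at least $\rho$. By \cite[\S4.1]{Fili} it is at most $-\frac{2}{400^2}\log|V|+\frac1{400}\log10^7$. Therefore
\begin{align*}
\log|W|&\le1664\log2+200\log10^7+80000\,\eta+5516\log|2\delta|-9803\,|\delta|\\
&\le4818+5516\Bigl(\log\frac{11032}{9803}-1\Bigr)<4818-4864<0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:larget}
If $t\ge2.6$, then $|W|<1$.
\end{lemma}
\begin{proof}
For each parameter $c=c_i$ we have $t\le R_c\le1.46\,t$ by \eqref{eq:R}. Every point of the two orbits has the form $\pm\sqrt{-c}\,\sqrt{1+\theta}$ with $|\theta|\le1/(R_c-1)$. Choose the sign in $x_1\pm y_1$ so that both terms carry the same sign in this representation. Since $\re\sqrt{1+\theta}\ge\sqrt{1-|\theta|}$, we have for all $k$
\[
|x_1\pm y_1|\ge2\sqrt{t(t-2)},\qquad\Bigl|\frac{x_k-y_k}{x_1\pm y_1}\Bigr|\le\Lambda:=\sqrt{\frac t{t-2}} .
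\]
The plus sign gives $|\delta|\le\Lambda$, on taking $k=2$. The minus sign gives $|\delta|\ge2(t-2)\Lambda>\Lambda$. So the sign is the same for all parameters.

For the plus sign let $Q=(x_5-y_5)/(x_1+y_1)$, a polynomial in $c$ of degree $e=14$ with leading coefficient $8\delta$. For the minus sign let $Q=(x_3-y_3)/\delta$, of degree $e=3$ with leading coefficient $4$. Compute $V$ in the basis $Q^{\lfloor\nu/e\rfloor}P_{\nu\bmod e}$ and apply Hadamard's inequality. The sums $\sum\lfloor\nu/e\rfloor$ are $5516$ and $26467$, the sums $\sum s(\nu\bmod e)$ are $712$ and $266$, and $200\log400+1664\log2<2352$. So in the two cases
\begin{align*}
\log|W|&\le2352+712\log(1.46\,t)-5516\log(4/\Lambda),\\
\log|W|&\le2352+266\log(1.46\,t)+5516\log(4t)-26467\log(4/\Lambda).
\end{align*}
Both right sides are convex in $\log t$, and both are less than $-300$ at $t=2.6$ and at $t=10$. This settles the range $t\le10$.

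For $t\ge10$, each $Q(c_i)$ lies within $2/(t-2)$ of $\{0,\pm1\}$, so $|Q^3-Q|\le10/t$ at these points. In the basis, replace $Q^r$ by $Q^{r\bmod3}(Q^3-Q)^{\lfloor r/3\rfloor}$. This lowers the two bounds by at least $1710\log(t/10)$ and $8690\log(t/10)$. These coefficients exceed those of $\log t$, which are $712$ and $5782$, and $\Lambda$ decreases with $t$. So the bounds stay negative.
\end{proof}

\subsection{Proof of Theorem \ref{thm:explicit}}
Since $W\ne0$, Lemmas \ref{lem:finite}, \ref{lem:smallt} and \ref{lem:larget} contradict the product formula. Hence $|S_{a,b}|<400$.

For the example use the coordinate $4z$, in which $f_c$ becomes $z\mapsto(z^2+16c)/4$ and the two points are $1$ and $3$. The map is even, so it is enough to follow the orbits up to sign:
\[
\begin{array}{l|l}
16c&\text{orbits}\\\hline
3&1\mapsto1,\quad3\mapsto3\\
-5&3\mapsto1\mapsto-1\\
-13&1\mapsto-3\mapsto-1\\
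-21&1\mapsto-5\mapsto1,\quad3\mapsto-3\\
-29&3\mapsto-5\mapsto-1\mapsto-7\mapsto5\\
-9+4w,\ \ w^2=-7&1\mapsto w-2\mapsto-3\mapsto w\mapsto w-4\mapsto-w\\
-17+4w,\ \ w^2=17&3\mapsto w-2\mapsto1\mapsto w-4\mapsto4-w
\end{array}
\]
Each of the last two rows gives two parameters, for a total of nine. \qed

\end{document}
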